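\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\car}{\curvearrowright}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Unique Cartan subalgebras for Gaussian actions]
{Unique Cartan subalgebras and W$^*$-superrigidity for Gaussian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arbitrary non-amenable countable group and let $\pi$ be a faithful orthogonal $\ell^p$-representation of $\Gamma$, for some $p<\infty$. We prove that the II$_1$ factor of the associated Gaussian action has a unique Cartan subalgebra, up to unitary conjugacy. For the regular representation this is a recent theorem of Zhao on Bernoulli actions. In general, the action need not even be a factor of a Bernoulli action. We deduce that it is W$^*$-superrigid if $\Gamma$ is icc and is either inner amenable or measure equivalent to a product of two infinite groups. The same conclusions hold for actions coinduced from such Gaussian actions of arbitrary subgroups.
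\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Introduction.}
A free ergodic probability measure preserving (pmp) action $\Gamma\car(X,\mu)$ of a countable group gives rise to a II$_1$ factor $M=L^\infty(X)\rtimes\Gamma$. The subalgebra $L^\infty(X)$ is {\it Cartan}: it is maximal abelian and its normalizer generates $M$. By Singer's theorem \cite{Si55}, the inclusion $L^\infty(X)\subset M$ determines the action up to orbit equivalence. The problem of recovering the action from $M$ therefore has two parts. One has to locate $L^\infty(X)$ among the Cartan subalgebras of $M$, and one has to recover the action from its orbits. The action is called {\it W$^*$-superrigid} if every free ergodic pmp action with the same II$_1$ factor is conjugate to it.

Bernoulli and Gaussian actions are the two basic families of deformable actions in Popa's deformation/rigidity theory. Popa's cocycle superrigidity theorems \cite{Po05,Po06} settle the second part of the problem for both families, over large classes of groups (see also \cite{Fu06,TD14}). Ioana \cite{Io10} then established W$^*$-superrigidity for Bernoulli actions of icc property (T) groups, and Ioana, Popa and Vaes \cite{IPV10} did so for product groups. Their theorems were carried over to mixing Gaussian actions by Boutonnet \cite{Bo12}. Drimbe treated actions coinduced from amenable almost malnormal subgroups, including the case of groups measure equivalent to products \cite{Dr17}, and Bernoulli actions of inner amenable groups \cite{Dr26}.

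All these results require some rigidity of $\Gamma$, and they only concern Cartan subalgebras which come from a second group action. The theorems of Ozawa--Popa \cite{OP07} and Popa--Vaes \cite{PV11,PV12} handle arbitrary Cartan subalgebras, but for special groups such as free and hyperbolic groups. Popa conjectured that for Bernoulli actions non-amenability alone is enough. This was proved very recently.

\vskip 0.05in
{\bf Theorem} (Zhao, \cite{Zh26}). If $\Gamma$ is non-amenable and $\Gamma\car X$ is a non-trivial Bernoulli action, then $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$, up to unitary conjugacy.

\subsection{Statement of the main results.}
Our main result is a theorem of the same kind for Gaussian actions.

\begin{definition}
An orthogonal representation $\pi$ of $\Gamma$ on a non-zero separable real Hilbert space $H$ is an {\it $\ell^p$-representation} if there is a total subset of $H$ such that $g\mapsto\langle\pi(g)\xi,\eta\rangle$ belongs to $\ell^p(\Gamma)$, for all $\xi,\eta$ in this subset. We always assume $p<\infty$. The {\it Gaussian action} of $\pi$ is the natural action of $\Gamma$ on the probability space $(X,\mu)$ of the centered Gaussian process $(x(\eta))_{\eta\in H}$ with covariance $\E[x(\xi)x(\eta)]=\langle\xi,\eta\rangle$.
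\end{definition}

\begin{main}\label{A}
Let $\Gamma$ be a non-amenable countable group, let $\pi$ be a faithful $\ell^p$-representation of $\Gamma$ and let $\Gamma\car X$ be its Gaussian action. Then $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$, up to unitary conjugacy.
\end{main}

\begin{example}
The regular representation gives the Bernoulli action with diffuse base. Next, let $\Gamma$ be any non-amenable group containing $\mathbb Z$. There are singular symmetric probability measures on the circle with Fourier coefficients in some $\ell^p$ \cite{WW38}. Inducing the corresponding representation of $\mathbb Z$ gives an $\ell^p$-representation of $\Gamma$. Its Gaussian action is not a factor of any Bernoulli action, since the spectrum of $\mathbb Z$ has a singular part. Further examples are obtained by restricting a non-trivial irreducible unitary representation of a connected non-compact simple Lie group with trivial center to a non-amenable discrete subgroup \cite{Co79}.
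\end{example}

Combining Theorem \ref{A} with cocycle superrigidity, we obtain Gaussian counterparts of \cite[Theorem A]{Dr26} and of the result on Bernoulli actions in \cite{Dr17}.

\begin{main}\label{B}
Let $\Gamma$ be an icc non-amenable group. Assume that $\Gamma$ is inner amenable, or that it is measure equivalent to a product of two infinite groups. Then the Gaussian action of every $\ell^p$-representation of $\Gamma$ is W$^*$-superrigid.
\end{main}

In the following corollary the subgroup is not assumed to be amenable or almost malnormal.

\begin{mcor}\label{C}
Let $\Sigma$ be any subgroup of an icc non-amenable group $\Gamma$. Let $\Gamma\car X$ be coinduced from the Gaussian action of an $\ell^p$-representation of $\Sigma$. Then $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra, up to unitary conjugacy. If $\Gamma$ is as in Theorem \ref{B}, then $\Gamma\car X$ is W$^*$-superrigid.
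\end{mcor}

\begin{remark}
Corollary \ref{C} needs some hypothesis on the action of $\Sigma$, because the examples of Connes and Jones \cite{CJ82} with two Cartan subalgebras are coinduced (see \cite[Section 1]{Dr17}). We do not know whether Theorem \ref{A} holds for all mixing representations that are weakly contained in the regular representation.
\end{remark}

\subsection{Comments on the proof of Theorem \ref{A}}
Suppose that $L^\infty(Y)$ is a second Cartan subalgebra. Left and right multiplication on $L^2(M)$ define a coupling $\sigma$ of $X$ and $Y$. The Gaussian deformation $\alpha_t$ defines couplings $\iota_t$ of $Y$ with itself. We borrow the general plan from \cite{Zh26}. Zhao studies the measure classes of these couplings, uses the irreducibility of the deformation bimodule as a zero-one law, and bounds return counts in order to show that the square of $\sigma$ is absolutely continuous. He concludes with an estimate for compressions by small projections.

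That estimate relies on the independence of the Bernoulli coordinates. Its direct analogue fails here: if $\pi$ is disjoint from the regular representation, then a Gaussian variable is almost fixed by projections of $L(\Gamma)$ of arbitrarily small trace. Our main technical contribution, Theorem \ref{cheap}, takes its place. It is proved on the Fock space of the noise, and it says that the deformation cannot be carried by small sets of {\it low complexity}.

We then have to produce such sets. If $\sigma$ becomes absolutely continuous after adding noise, we build them in Section \ref{sectionc} from paths along which two points of $Y$ stay close. Otherwise, Gaussian isoperimetry provides a linear functional of the noise which detects the singularity. In Section \ref{sections} we add up translates of this functional along the random walks constructed in Section \ref{sectionw}. The proof does not use Zhao's theorem.

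\section{Preliminaries}

\subsection{Terminology.}
We denote by $\lambda$ the regular representation of $\Gamma$, by $\tau$ the trace of a tracial von Neumann algebra and by $E_Q$ the conditional expectation onto a subalgebra $Q$. Norms of measures are total variation norms. If $L^\infty(Z)$ and $L^\infty(Z')$ act on a Hilbert space on the left and on the right, the {\it spectral measure} of a vector $\xi$ is the measure $B\times B'\mapsto\|1_B\xi1_{B'}\|^2$ on $Z\times Z'$. We fix a length function $|\cdot|$ on $\Gamma$ whose balls grow at most exponentially. For instance, one can enumerate $\Gamma$, give the $j$-th element weight $j$ and take the weighted word length.

We will use the following two results.
\begin{itemize}
\item \cite{SW82} The product of a mixing pmp action with an ergodic non-singular action on a non-atomic space is ergodic.
\item \cite{Th96} Let a countable group act on a standard Borel space. If two finite measures $m,m'$ agree on invariant sets, then they are {\it equidecomposable}: $m=\sum_gm_g$ and $m'=\sum_gg_*m_g$, for some positive measures $m_g$.
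\end{itemize}

\subsection{Gaussian actions and their deformation.}\label{gaussian}
Let $\Gamma$ and $\pi$ be as in Theorem \ref{A}. Fix an even integer $k$ and a countable dense $\Gamma$-invariant $\mathbb Q$-subspace $H_0\subset H$ all of whose matrix coefficients are in $\ell^k(\Gamma)$. We realize $X$ as the space of $\mathbb Q$-linear maps $H_0\to\mathbb R$, with $(gx)(\eta)=x(\pi(g)^{-1}\eta)$. The action is free and mixing.

The representation $\pi^{\otimes k}$ has a total set of vectors with summable coefficients. Hence its tensor product with any representation embeds in a multiple of $\lambda$. The Koopman representation $\pi_X$ on $L^2_0(X)$ is the sum of the symmetric powers of $\pi$. So $\pi_X^{\otimes k}$ also embeds in a multiple of $\lambda$.

Put $A=L^\infty(X)$, $M=A\rtimes\Gamma$ and $\tilde M=L^\infty(X\times X)\rtimes\Gamma$. We write $(x,w)$ for a point of $X\times X$ and call $w$ the {\it noise}. Set
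$$x_t=\cos(t)x+\sin(t)w,\qquad x_t^\perp=-\sin(t)x+\cos(t)w.$$
Under $\mu\otimes\mu$, these two variables are independent and have law $\mu$. The rotation $(x,w)\mapsto(x_t,x_t^\perp)$ defines an automorphism $\alpha_t$ of $\tilde M$ which fixes the canonical unitaries $u_g$ and sends $f(x)$ to $f(x_t)$. We always take $0<t<\pi/2$. Then $P_t=E_M\circ\alpha_t$ is a positive contraction of $L^2(M)$. Therefore
\begin{equation}\label{transversality}
\|\alpha_t(\xi)-\xi\|_2^2\le2\|\alpha_t(\xi)-P_t(\xi)\|_2^2,\quad\text{for all }\xi\in L^2(M).
\end{equation}
The same holds after tensoring with any Hilbert space.

\subsection{Couplings associated to a second Cartan subalgebra.}

\begin{assumption}\label{assumption}
Until the end of Section \ref{sections}, $D=L^\infty(Y,\nu)$ is a Cartan subalgebra of $M$ which is not unitarily conjugate to $A$.
\end{assumption}

Let $\mathcal N$ be the normalizer of $D$. Each $v\in\mathcal N$ acts on $Y$ by $vdv^*=d\circ v^{-1}$. Fix a countable subgroup $\Lambda\subset\mathcal N$ which generates $M$ together with $D$. We will enlarge $\Lambda$ whenever finitely many other normalizers are needed. For a finite partition $\mathcal P$ of $Y$, let $\Delta_{\mathcal P}\subset Y\times Y$ be the set of pairs which lie in the same cell.

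Let $d\in D$ act on $L^2(\tilde M)$ by left multiplication by $d$ and by right multiplication by $\alpha_t(d)$. Denote by $\iota_{t,\xi}$ the spectral measure of $\xi$ and put $\iota_t=\iota_{t,1}$. The spectral measure of $v\alpha_t(v)^*$ is $(v\times v)_*\iota_t$. So, for all $v\in\mathcal N$ and all $\mathcal P$,
\begin{equation}\label{almost}
\|(v\times v)_*\iota_t-\iota_t\|\to0\quad\text{and}\quad\iota_t(\Delta_{\mathcal P})\to1,\quad\text{as }t\to0.
\end{equation}
The next two lemmas are adapted from \cite[Lemmas 2.1, 2.5 and 3.1]{Zh26}.

\begin{lemma}\label{irreducible}
If $E\subset Y\times Y$ is $\Lambda\times\Lambda$-invariant and $\iota_t(E)>0$, then every $\iota_{t,\xi}$ is concentrated on $E$.
\end{lemma}

{\it Proof.} The spectral projection of $E$ is $M$-$\alpha_t(M)$-bimodular. It suffices to show that every bimodular operator $T$ is scalar. The vector $1$ is cyclic, since $x$ and $x_t$ determine $w$. Write $T1=\sum_gf_gu_g$. This vector commutes with $\Gamma$. So $f_g=0$ unless the centralizer of $g$ has finite index, and in that case $f_g$ is constant by mixing.

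The subspaces $L^2(X\times X)u_g$ are $A$-$\alpha_t(A)$-bimodules, and the spectral measure of $u_g$ is the law of $(x,g^{-1}x_t)$. If $g\ne e$ has a finite index centralizer, this law and the law of $(x,x_t)$ are distinct ergodic measures for the centralizer. Thus they are mutually singular. Since the spectral measure of $T1$ is absolutely continuous with respect to that of $1$, we get $T1\in\mathbb C1$.
\hfill$\blacksquare$

\vskip 0.05in
Put $\Omega=X\times Y$. Let $\sigma_*$ be the $A$-$D$ spectral measure of $1\in L^2(M)$. Let $\sigma$ be a convex combination, with positive coefficients, of all the measures $(g\times\mathrm{id})_*\sigma_*$, $g\in\Gamma$. Its marginals are $\mu$ and $\nu$. Write $\sigma=\int\sigma_y\otimes\delta_y\,d\nu(y)$.

\begin{lemma}\label{coupling}
The measure $\sigma$ is quasi-invariant under $\Gamma\times\Lambda$. The $\Gamma$-invariant functions on $(\Omega,\sigma)$ are the functions of $y$, and the $\Lambda$-invariant functions are the functions of $x$. For a.e. $y$, the measure $\sigma_y$ is non-atomic, is quasi-invariant and ergodic under $\Gamma$, and is equivalent to $\sigma_{vy}$ for all $v\in\Lambda$.
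\end{lemma}

{\it Proof.} The spaces $Au_g$ span $L^2(M)$, so $\sigma$ has the same null sets as the joint projection valued measure. The actions of $g$ and $v$ are implemented by left multiplication by $u_g$ and right multiplication by $v^*$. This gives quasi-invariance. The spectral projection of a $\Gamma$-invariant set commutes with the left action of $M$ and the right action of $D$. Hence it is right multiplication by an element of $D'\cap M=D$. The case of $\Lambda$ is symmetric.

Only non-atomicity remains. The vector $e_D\in L^2(\langle M,e_D\rangle)$ has $A$-$A$ spectral measure $\int(\sigma_*)_y\otimes(\sigma_*)_y\,d\nu(y)$. If $\sigma_y$ has atoms for a non-null set of $y$, this measure charges the diagonal. Then $L^2(\langle M,e_D\rangle)$ has a non-zero $A$-central vector. By \cite[Theorem A.1]{Po01}, the Cartan subalgebras $A$ and $D$ are then unitarily conjugate, a contradiction.
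\hfill$\blacksquare$

\vskip 0.05in
Let $\sigma^t$ be the law of $(x_t,y)$, where $(x,y)$ has law $\sigma$ and the noise is independent. Let $\Theta=\int\sigma_y\otimes\sigma_y\,d\nu(y)$. Let $\Theta^t$ be the law of $(x_t,x'_t)$, where $(x,x')$ has law $\Theta$ and the noises $w,w'$ are independent of $(x,x')$ and of each other.

\begin{lemma}\label{zeroone}
Either $\sigma^t\ll\mu\otimes\nu$ or $\sigma^t\perp\mu\otimes\nu$. Either $\Theta^t\ll\mu\otimes\mu$ or $\Theta^t\perp\mu\otimes\mu$.
\end{lemma}

{\it Proof.} The saturation of a null set is null. So it suffices to show that sets invariant under $\Gamma\times\Lambda$, respectively $\Gamma\times\Gamma$, have measure $0$ or $1$. An invariant function of $(x,y,w)$ does not depend on $y$, by Lemma \ref{coupling}. It is then constant, since $\Gamma\car X\times X$ is ergodic. Next, $\sigma_y\otimes\mu$ is $\Gamma$-ergodic by \cite{SW82}. So a $\Gamma\times\Gamma$-invariant event for $(x_t,x_t')$ has conditional probability $0$ or $1$ given $y$. This probability is $\Lambda$-invariant, hence constant.
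\hfill$\blacksquare$

\vskip 0.05in
We write the Radon--Nikodym cocycle of $\Gamma\times\Lambda\car(\Omega,\sigma)$ as $r(\omega')/r(\omega)$. Thus $r$ is a measure on each orbit, defined up to a scalar. For every Borel function $\Phi\ge0$ on the orbit relation,
\begin{equation}\label{transport}
\int\sum_{\omega'}\Phi(\omega,\omega')\,d\sigma(\omega)=\int\sum_\omega\frac{r(\omega)}{r(\omega')}\Phi(\omega,\omega')\,d\sigma(\omega').
\end{equation}
In particular, a Markov kernel along orbits which preserves $\sigma$ also preserves $r$. For $\omega=(x,y)$, put $B_m(\omega)=\{(gx,y):|g|\le m\}$. Since $\sigma_y$ is ergodic and non-atomic, it is conservative. Hence $r(B_m(\omega))/r(\omega)\to\infty$ almost everywhere.

\section{Random walks on the coupling}\label{sectionw}

We will move a point $(x,y)$ by applying normalizers to $y$ and elements of $\Gamma$ to $x$. We need walks which use finitely many group elements and still have a spectral gap.

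\begin{definition}
Let a countable group $\mathcal G$ act in a Borel way on a standard probability space $(Z,\rho)$. Let $S$ be a finite set with an involution $s\mapsto\bar s$. A {\it walk} is a probability measure $\kappa$ on $Z\times S\times\mathcal G$ whose projection to $Z\times S$ is the product of $\rho$ and the uniform measure. In a triple $(z,s,\gamma)$ we call $s$ the {\it proposal} and $\gamma$ the {\it label}. Denote by $\kappa^*$ the image of $\kappa$ under $(z,s,\gamma)\mapsto(\gamma z,\bar s,\gamma^{-1})$. A measure is {\it symmetric} if it is fixed by this operation.
\end{definition}

A symmetric measure $\kappa'\le\kappa$ defines a stationary reversible Markov chain $(z_j)$, as follows. The point $z_0$ has law $\rho$. The proposals are uniform, independent of each other and independent of $z_0$. Given the current point $z$ and the proposal $s$, we draw $\gamma$ according to $\kappa$. With probability $d\kappa'/d\kappa$ we accept the step and move to $\gamma z$. Otherwise we reject it, stay at $z$ and use the identity as label.

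Suppose that a homomorphism $\mathcal G\to\Gamma$, $\gamma\mapsto\bar\gamma$, is given. Define an operator $T_{\kappa'}$ on $L^2(Z;\ell^2\Gamma)$ by
$$\langle T_{\kappa'}f,f'\rangle=\int\langle\lambda(\bar\gamma)^{-1}f(\gamma z),f'(z)\rangle\,d\kappa'.$$
We say that $\kappa$ {\it lies over} a walk $\kappa_0$ on $Z_0$ if there is a measure preserving map $\phi:Z\to Z_0$ with the following property. Given $z$, the pair $(\phi(\gamma z),\bar\gamma)$ has the same law as the endpoint and the $\Gamma$-label of a $\kappa_0$-step from $\phi(z)$.

The next lemma uses a pruning argument which is familiar in invariant percolation, compare \cite{BLPS99}.

\begin{lemma}\label{trim}
Let $\kappa'\le\kappa$ be symmetric of mass at least $1-\delta$. There are a set $G\subset Z$ with $\rho(G)\ge1-3\delta$ and a symmetric measure $\kappa''\le\kappa'$ of mass at least $1-3\delta$, such that the chain of $\kappa''$ never leaves $G$.

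Moreover, suppose that $\kappa$ lies over a symmetric walk $\kappa_0$ with $\|T_{\kappa_0}\|\le1/6$. Then the transition operator of this chain on $L^2(G;\ell^2\Gamma)$ has norm at most $5/6$.
\end{lemma}

We call the chain of $\kappa''$ the {\it trimmed chain}.

\vskip 0.05in
{\it Proof.} For $G'\subset Z$, let $e(G')$ be the $\kappa'$-mass of the steps with both endpoints in $G'$. Put $G_0=Z$. Obtain $G_{j+1}$ from $G_j$ by removing the points at which the probability of an accepted $\kappa'$-step into $G_j$ is less than $1/3$. By symmetry, $e(G_j)-e(G_{j+1})\le\frac23\rho(G_j\setminus G_{j+1})$. So $G=\bigcap_jG_j$ satisfies
$$\rho(G)\ge e(G)\ge1-\delta-\tfrac23(1-\rho(G)).$$
This gives $\rho(G)\ge e(G)\ge1-3\delta$. Let $\kappa''$ be the restriction of $\kappa'$ to the steps inside $G$.

At every point of $G$ the rejection probability is at most $2/3$. It remains to check that $\|T_{\kappa''}\|\le1/6$. Put $\hat f(z_0,h)=\E[\,|f(z,h)|^2\mid\phi(z)=z_0]^{1/2}$. Push the measure $|f(z,h)|^2d\kappa''$ forward to the triple $(\phi(z),\phi(\gamma z),\bar\gamma)$. Since $\kappa''\le\kappa$, the result is at most $\hat f(\phi(z),h)^2$ times the law of this triple under $\kappa_0$. By symmetry, the same holds at the other endpoint. The Cauchy--Schwarz inequality now gives $|\langle T_{\kappa''}f,f\rangle|\le\langle T_{\kappa_0}\hat f,\hat f\rangle\le\|f\|^2/6$.
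\hfill$\blacksquare$

\begin{lemma}\label{base}
After enlarging $\Lambda$, there are a finite family $(v_s)_{s\in S}$ in $\Lambda$ with $v_{\bar s}=v_s^{-1}$ and a symmetric walk $\kappa_0$ for $\Gamma\times\Lambda\car(\Omega,\sigma)$, such that the proposal $s$ always has a label of the form $(g,v_s)$ and $\|T_{\kappa_0}\|\le1/6$.
\end{lemma}

{\it Proof.} A {\it lift} of $v\in\mathcal N$ is a probability measure on triples $(x,y,g)$ under which both $(x,y)$ and $(gx,vy)$ have law $\sigma$. If these two images are only dominated by $\sigma$, we speak of a {\it partial lift}. Every partial lift is dominated by a lift. Indeed, after applying $v$ to the first one, the two leftover measures have the same $Y$-marginal. By Lemma \ref{coupling} they are $\Gamma$-equidecomposable. Lifts can be reversed and composed. For a partial lift $l$ of $v$ and $f\in L^2(\Omega;\ell^2\Gamma)$, put
$$\mathcal E_l(f)=\int\|f(x,y)-\lambda(g)^{-1}f(gx,vy)\|^2\,dl.$$

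Since $\Gamma$ is non-amenable, there is a finite symmetric family $(g_s)$ in $\Gamma$ such that the average of the $\lambda(g_s)$ has norm at most $1/6$. The measures $(g_s\times\mathrm{id})_*\sigma$ and $\sigma$ are $\Lambda$-equidecomposable. After symmetrizing, we get a symmetric walk on $\Omega$ in which the proposal $s$ has a label $(g_s,v)$, with $v$ random. It lies over the walk on a point defined by $(g_s)$. Restrict it to a large finite set of labels and apply Lemma \ref{trim}. Then split $\kappa''$ according to $v$. We obtain a non-null set $G$ and finitely many lifts $l$ such that $\|1_Gf\|^2\le3\sum_l\mathcal E_l(f)$.

Choose $c>0$ such that $Y_0=\{y:\sigma_y(\{x:(x,y)\in G\})\ge c\}$ is non-null. Finitely many sets $v^{-1}Y_0$, with $v\in\mathcal N$, cover $Y$. For each such $v$, equidecomposition gives a partial lift $l$ which carries $c\sigma|_{X\times v^{-1}Y_0}$ to a measure dominated by $\sigma|_G$. Hence
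$$c\|1_{X\times v^{-1}Y_0}f\|^2\le2\|1_Gf\|^2+2\mathcal E_l(f).$$
Altogether, $\|f\|^2\le C\sum_l\mathcal E_l(f)$ for a finite family of lifts. So the operator $T$ of the walk formed by these lifts and their reversals satisfies $T\le1-c'$, for some $c'>0$. A large power of $(1+T)/2$ is the operator of the required walk.
\hfill$\blacksquare$

\vskip 0.05in
We fix $\kappa_0$ from now on. Put $\vartheta=(5/6)^{1/k}$ and $K=4/(1-\vartheta)$.

\begin{lemma}\label{correlation}
Let $(z_j)$ be a trimmed chain for a walk which lies over $\kappa_0$, with $\delta$ and $G$ as in Lemma \ref{trim}. Let $g_j=\bar\gamma_j\cdots\bar\gamma_1$ be the product of the first $j$ $\Gamma$-labels. Let $\Gamma\car W$ be a pmp action and let $w\in W$ be a random point independent of the chain. Given a Borel map $F$ from $Z\times W$ to the unit ball of $H$, put $F_j=\pi(g_j)^{-1}F(z_j,g_jw)$.
\begin{enumerate}
\item Let $F'$ be a random vector of norm at most $1$, which is conditionally independent of the chain given $(z_0,w)$. Then $\E[1_G(z_0)|\langle F',F_j\rangle|]\le\vartheta^j$. In particular, $\E[1_G(z_0)|\langle F_i,F_j\rangle|]\le\vartheta^{|i-j|}$.
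\item Suppose that $\delta\le1/100$ and that $\mathcal S\subset Z\times W$ has measure at least $9/10$. With positive probability, for all large $n$ there is $I\subset\{1,\dots,n\}$ such that
$$|I|\ge n/2,\qquad(z_j,g_jw)\in\mathcal S\ \text{ for }j\in I,\qquad\Big\|\sum_{j\in I}F_j\Big\|^2\le Kn.$$
\end{enumerate}
\end{lemma}

{\it Proof.} (1) The representation of $\Gamma$ on $L^2(W;H^{\otimes k})$ embeds in a multiple of $\lambda$. By Lemma \ref{trim}, the $L^2$-norm of $1_G(z_0)\E[F_j^{\otimes k}\mid z_0,w]$ is at most $(5/6)^j$. Thus $\E[1_G(z_0)\langle F',F_j\rangle^k]\le(5/6)^j$, and $k$ is even. The last assertion follows by stationarity.

(2) We apply Birkhoff's theorem twice. The limiting frequency of the times with $(z_j,g_jw)\notin\mathcal S$ has mean at most $1/10$. So it is at least $1/2$ with probability at most $1/5$. The stationary sequence $R_i=2\cdot1_G(z_0)\sum_{j\ge i}|\langle F_i,F_j\rangle|$ has mean at most $K/2$. So its limiting average is at least $K$ with probability at most $1/2$. Finally, $\rho(Z\setminus G)\le3/100$. These three probabilities add up to less than $1$.
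\hfill$\blacksquare$

\section{Spectral sets of low complexity}\label{sectionc}

\subsection{The main estimate}
Fix $t$. We consider two Markov kernels $\beta=(\beta_y)_{y\in Y}$ from $Y$ to a space $C$.
\begin{itemize}
\item The {\it identity kernel}: $C=Y$ and $\beta_y=\delta_y$.
\item The {\it Gaussian kernel}: $C=X\times X$ and $\beta_y$ is the law of $(x_t,w')$, where $(x,w,w')$ has law $\sigma_y\otimes\mu\otimes\mu$.
\end{itemize}
Put $\bar\beta=\int\beta_y\,d\nu(y)$, which equals $\nu$ or $\mu\otimes\mu$. If $m$ is a measure on a product $Z\times Y$, we write $m\beta$ for the measure on $Z\times C$ obtained by applying $\beta$ to the second coordinate.

\begin{definition}
Let $E\subset Y\times C$ be a Borel set. If the sections $E^c=\{y:(y,c)\in E\}$ take $N<\infty$ distinct values, the {\it complexity} of $E$ is $L(E)=1+\log N$. A sequence $(E_n)$ is {\it cheap} if $L(E_n)^k\cdot(\nu\otimes\bar\beta)(E_n)$ tends to $0$ exponentially fast.
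\end{definition}

\begin{theorem}\label{cheap}
Let $\beta$ be one of the two kernels and suppose that $\sigma^t\beta\ll\mu\otimes\bar\beta$. Then $(\iota_t\beta)(\liminf_nE_n)=0$, for every cheap sequence $(E_n)$.
\end{theorem}

Fix a unit vector $\eta\in H_0$. Let $\chi$ be the unbounded function $(x,w)\mapsto w(\eta)$ and put $B=\sum_g|\langle\pi(g)\eta,\eta\rangle|^k$. The proof of the theorem rests on the following lemma.

\begin{lemma}\label{fock}
Let $p\in M$ be a projection and let $q\ge1$ be an integer. Let $e\in A$ be the indicator function of the set $\{E_A(p)\le q^{-k}\}$. Then
$$\|pe\chi^2p\|_{L^q(\tilde M)}\le C_0:=4k+2^{k+2}B.$$
\end{lemma}

{\it Proof.} Write vectors of $L^2(\tilde M)$ as $\xi=\sum_gu_g\xi_g$. We view $\xi_g(x)$ as an element of the $L^2$-space of the noise, that is, of the symmetric Fock space of $H$. Left multiplication by $p$ is given by a field of projections $p(x)$ on $\ell^2(\Gamma)$. It does not involve the noise, and $p(x)_{gg}=E_A(p)(gx)$. At the index $g$, the projection $e$ acts as $e(gx)$. The function $\chi$ acts as $a_g+a_g^*$, where $a_g$ is the annihilation operator of $\pi(g)^{-1}\eta$.

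Let $\varphi$ be a Fock vector of degree at most $d$. We have $\|(a_g+a_g^*)\varphi\|^2\le\langle(4a_g^*a_g+2)\varphi,\varphi\rangle$. Every integer $j\ge0$ satisfies $j\le k-1+j(j-1)\cdots(j-k+1)$. Therefore
\begin{equation}\label{number}
\|(a_g+a_g^*)\varphi\|^2\le4k\|\varphi\|^2+4\|a_g^k\varphi\|^2.
\end{equation}
The Gram matrix of the vectors $(\pi(g)^{-1}\eta)^{\otimes k}$ has norm at most $B$. In degree $j$, the operator $a_g^k$ is the contraction with this vector multiplied by $\sqrt{j!/(j-k)!}$. Therefore
\begin{equation}\label{bessel}
\sum_g\|a_g^k\varphi\|^2\le Bd^k\|\varphi\|^2.
\end{equation}

Now let $\xi=p\xi$ have degree at most $d$ in the noise. Since $\sum_h|p(x)_{gh}|^2=p(x)_{gg}$, we have
$$\|a_g^k\xi_g(x)\|^2\le p(x)_{gg}\sum_h\|a_g^k\xi_h(x)\|^2.$$
Sum over the $g$ with $e(gx)=1$, integrate in $x$, and use \eqref{number} and \eqref{bessel}. This gives $\|e\chi\xi\|_2^2\le(4k+4Bq^{-k}d^k)\|\xi\|_2^2$. Hence the compression of the positive operator $T=pe\chi^2p$ to the vectors of degree at most $2q$ has norm at most $C_0$. The vectors $1,T1,\dots,T^q1$ all have degree at most $2q$. So $\tau(T^q)\le C_0^q$.
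\hfill$\blacksquare$

\vskip 0.05in
{\bf Proof of Theorem \ref{cheap}.} Suppose that $(\iota_t\beta)(\liminf_nE_n)>0$.

\vskip 0.05in
\noindent{\bf Claim.} We may assume that $(\iota_{t,\xi}\beta)(E_n)\to\|\xi\|_2^2$, for all $\xi\in L^2(\tilde M)$.

\vskip 0.05in
\noindent{\it Proof of the Claim.} Let $\Gamma_1=\Lambda$ for the identity kernel and $\Gamma_1=\Gamma$ for the Gaussian kernel. This group acts on $C$ and preserves $\bar\beta$. Let $E$ be the $\Lambda\times\Gamma_1$-saturation of $\liminf_nE_n$, with sections $E_y\subset C$.

For a.e. $y'$, we have $\beta_{y'}(E_y)\in\{0,1\}$ for all $y$. For the Gaussian kernel this holds because $E_y$ is $\Gamma$-invariant and $\sigma_{y'}\otimes\mu\otimes\mu$ is ergodic. The set $\{(y,y'):\beta_{y'}(E_y)=1\}$ is $\Lambda\times\Lambda$-invariant, where for the Gaussian kernel we use that $\sigma_{vy'}\sim\sigma_{y'}$. It has positive $\iota_t$-measure. By Lemma \ref{irreducible}, every $\iota_{t,\xi}\beta$ is concentrated on $E$.

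Now replace $E_n$ by the union of its translates under the first $n$ elements of $\Lambda\times\Gamma_1$. Its measure and complexity are multiplied by at most $n$. The lower limit of the new sets contains $E$.
\hfill$\square$

\vskip 0.05in
Put $\varepsilon_n=(\nu\otimes\bar\beta)(E_n)$. Choose integers $q_n\ge L(E_n)$ such that $q_n\to\infty$ and $q_n^k\varepsilon_n\to0$. Let $p_1,\dots,p_N\in D$ be the indicator functions of the sections of $E_n$; we omit $n$ from this notation. Let $e_i\in A$ be the indicator function of $\{E_A(p_i)\le q_n^{-k}\}$.

Realize $\beta_y$ as the law of $c(y,u)$, where $c$ is Borel and $u$ is uniform in $[0,1]$. Let $d_i^u\in D$ be the indicator function of the set of $y$ for which $E_n^{c(y,u)}$ is the $i$-th section. For each $u$, the projections $d_i^u$ add up to $1$. By the Claim, the orthogonal projections
$$\Pi^u\xi=\sum_ip_i\,\xi\,\alpha_t(d_i^u)$$
satisfy $\int\|\Pi^u\xi-\xi\|_2^2\,du\to0$, for all $\xi$.

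By Markov's inequality, the set $\{(x,c):E_A(1_{E_n^c})(x)>q_n^{-k}\}$ has $\mu\otimes\bar\beta$-measure at most $q_n^k\varepsilon_n$. By hypothesis, its $\sigma^t\beta$-measure also tends to $0$. For $a\in A$ and $d\in D$ we have $\tau(a\alpha_t(d))=\int P_t(a)(x)d(y)\,d\sigma_*$, and $\sigma_*$ is dominated by a multiple of $\sigma$. It follows that
$$\int\sum_i\tau\big((1-e_i)\alpha_t(d_i^u)\big)\,du\to0.$$

Let $f$ be a non-zero bounded function of the noise. It commutes with each $e_i$. Hence, for a suitable choice of $u=u_n$, the vectors
$$f_n=\sum_ie_ip_if\alpha_t(d_i^u)$$
converge to $f$ in $L^2(\tilde M)$. Put $b_i=f\alpha_t(d_i^u)f^*\ge0$, so that $\sum_i\|b_i\|_1=\|f\|_2^2$. Write $q=q_n$. By H\"older's inequality and Lemma \ref{fock},
\begin{align*}
\|\chi f_n\|_2^2=\sum_i\tau(p_ie_i\chi^2p_i\,b_i)&\le C_0\|f\|_\infty^{2/q}\sum_i\|b_i\|_1^{1-1/q}\\
&\le C_0\|f\|_\infty^{2/q}N^{1/q}\|f\|_2^{2-2/q}.
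\end{align*}
Here $N^{1/q}\le3$. Multiplication by $\chi$ is a closed operator, so in the limit $\|\chi f\|_2^2\le3C_0\|f\|_2^2$. As $f$ is arbitrary, the Gaussian variable $\chi$ is bounded. This is absurd.
\hfill$\blacksquare$

\subsection{The absolutely continuous case}
The proof of the next lemma is Ozawa and Popa's weak compactness argument \cite{OP07}.

\begin{lemma}\label{compact}
At least one of the following holds.
\begin{enumerate}
\item For small $t$, the measure $\iota_t$ charges the diagonal of $Y\times Y$.
\item There are a finite symmetric family $(v'_s)_{s\in S'}$ in $\mathcal N$, a finite partition $\mathcal P$ and $b>0$ with the following property. A pair with law $\nu\otimes\nu$, moved by independent uniform steps $v'_s\times v'_s$, stays in $\Delta_{\mathcal P}$ at all times $0,\dots,n$ with probability at most $e^{-bn}$.
\end{enumerate}
\end{lemma}

{\it Proof.} Suppose that (2) fails. Then the compression of every lazy symmetric averaging operator to every $L^2(\Delta_{\mathcal P},\nu\otimes\nu)$ has norm $1$. So there is a net of unit vectors $\eta_n\in L^2(D)\otimes L^2(D)$ which is asymptotically invariant under $\mathrm{Ad}\,v\otimes\mathrm{Ad}\,v$, for all $v\in\mathcal N$, and under multiplication by $d\otimes d^*$, for all unitaries $d\in D$.

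Projections of $D$ with the same trace are conjugate under $\mathcal N$. Hence $\tau$ is the only $\mathcal N$-invariant state on $D$, and $\langle(d\otimes1)\eta_n,\eta_n\rangle\to\tau(d)$. Put $\eta_n^t=(\alpha_t\otimes1)\eta_n\in L^2(\tilde M)\otimes L^2(D)$. It follows that, for all $a\in\tilde M$, the left and right products of $a\otimes1$ with $\eta_n$ or $\eta_n^t$ have norms tending to $\|a\|_2$.

Let $\zeta_n^t$ be the component of $\eta_n^t$ in $\mathcal K\otimes L^2(D)$, where $\mathcal K=L^2(\tilde M)\ominus L^2(M)=L^2_0(X)\otimes L^2(M)$. For $v\in\mathcal N$ we have
$$\limsup_n\|(\mathrm{Ad}\,v\otimes\mathrm{Ad}\,v)\zeta_n^t-\zeta_n^t\|\le2\|\alpha_t(v)-v\|_2.$$
We claim that $\lim_{t\to0}\limsup_n\|\zeta_n^t\|=0$. Otherwise, a limit of the normalized vector states gives an $\mathcal N$-central state on the commutant of the right $M$-action on $\mathcal K$. Its restriction to $M$ is dominated by a multiple of $\tau$, so it is $M$-central. Restricting it to $\mathbb B(L^2_0(X))\otimes1$ gives an $\mathrm{Ad}\,\pi_X$-invariant state. Then $\pi_X\otimes\pi_X$ has almost invariant vectors \cite{Be90}, and so does $\pi_X^{\otimes k}$. This contradicts the non-amenability of $\Gamma$.

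By \eqref{transversality}, $\lim_{t\to0}\limsup_n\|\eta_n^t-\eta_n\|=0$. For every unitary $d\in D$, the vector $\eta_n^t$ is asymptotically fixed by $\alpha_t(d)\otimes d^*$. Thus $\|\alpha_t(d)-d\|_2\le2\limsup_n\|\eta_n^t-\eta_n\|$. For small $t$ we get $\mathrm{Re}\,\tau(d\alpha_t(d)^*)\ge1/2$ for all such $d$. Averaging over the $\mathcal P$-measurable unitaries gives $\iota_t(\Delta_{\mathcal P})\ge1/2$ for all $\mathcal P$. So (1) holds.
\hfill$\blacksquare$

\begin{proposition}\label{notac}
There is $t_0\in(0,\pi/2)$ such that $\sigma^{t_0}\perp\mu\otimes\nu$.
\end{proposition}

{\it Proof.} Otherwise, by Lemma \ref{zeroone}, Theorem \ref{cheap} applies to the identity kernel for every $t$. If $\mathcal P_n$ has $2^n$ cells of equal measure, then $(\Delta_{\mathcal P_n})$ is a cheap sequence of sets containing the diagonal. So we are in case (2) of Lemma \ref{compact}.

Choose $0<\varepsilon<1/4$ such that $\{1,\dots,n\}$ has at most $e^{bn/(8k)}$ subsets of size at most $\varepsilon n$. Let $\mathbf s$ be a sequence in $S'$. Define $E_n(\mathbf s)$ as the set of pairs $(y,y')$ which stay in $\Delta_{\mathcal P}$ along some word obtained from $s_1,\dots,s_n$ by deleting at most $\varepsilon n$ letters. The section at $y'$ is determined by the cells which $y'$ visits along these words. So the complexity is $O(ne^{bn/(8k)})$. For random $\mathbf s$, the expected $\nu\otimes\nu$-measure is at most $e^{bn/8-3bn/4}$. By the Borel--Cantelli lemma, $(E_n(\mathbf s))$ is cheap for a.e. $\mathbf s$.

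Let $\kappa$ be the walk on $(Y\times Y,\iota_t)$ with labels $v'_s\times v'_s$. Let $\kappa'$ be the restriction of $\kappa\wedge\kappa^*$ to the steps with both endpoints in $\Delta_{\mathcal P}$. By \eqref{almost}, its mass exceeds $1-\varepsilon$ for small $t$. By Birkhoff's theorem, with positive probability the chain of $\kappa'$ rejects with limiting frequency less than $\varepsilon$. Thus $\iota_t(\liminf_nE_n(\mathbf s))>0$ for a non-null set of $\mathbf s$. This contradicts Theorem \ref{cheap}.
\hfill$\blacksquare$

\section{Singular couplings}\label{sections}

Throughout this section we fix $t_0$ as in Proposition \ref{notac}.

\subsection{Linear tests for singularity}
Since $x_t^\perp$ is independent of $x_t$, any $H_0$-valued functions $U_1,\dots,U_N$ of $x_t$ satisfy
\begin{equation}\label{tail}
\Prob\big(\|U_i\|^2\le a\text{ and }x_t^\perp(U_i)\ge b\text{ for some }i\big)\le Ne^{-b^2/(2a)},\quad\text{for }a,b>0.
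\end{equation}
The next lemma shows that a singular coupling allows one to choose a direction in which $x_t^\perp$ is large. It uses the semi-log-convexity of smoothed densities, an idea which also appears in \cite{EL18}.

\begin{lemma}\label{test}
Let $x$ have law $\mu$ and let $c$ be a random element of a standard Borel space $C$, with law $m$. Let the noise be independent of $(x,c)$. Suppose that the law of $(x_t,c)$ is singular to $\mu\otimes m$. Then for all $Q,\delta>0$ there is a Borel map $F:X\times C\to H_0$ such that
$$\Prob\big(x_t^\perp(F(x_t,c))\ge Q\big)\ge1-\delta.$$
The map $F$ has finite range, satisfies $\|F\|\le1$, and depends on $c$ only through a finite partition.
\end{lemma}

{\it Proof.} Let $V$ be the real span of finitely many vectors of $H_0$, with its standard Gaussian measure $\gamma$. Let $u,u^\perp\in V$ represent the restrictions of $x_t,x_t^\perp$ to $V$. Fix a finite partition of $C$ and let $i$ be the cell containing $c$. Given $i$, the vector $u$ has a positive continuous density $f_i$ with respect to $\gamma$. Mehler's formula gives
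$$\frac{f_i(u+h)}{f_i(u)}=\E\Big[\exp\big(-\cot(t)\langle h,u^\perp\rangle-\tfrac12\cot^2(t)\|h\|^2\big)\ \Big|\ u,i\Big],\quad h\in V.$$

Let $Z_i$ be the set of $u$ for which no $h\in H_0\cap V$ with $\|h\|\le1$ satisfies $\Prob(\langle h,u^\perp\rangle\ge Q\mid u,i)\ge1-\delta/2$. For $u\in Z_i$ and $\|h\|\le1$ we get $f_i(u+h)\ge a f_i(u)$, where $a>0$ depends only on $Q,\delta,t$. So $\{f_i>a\ell\}$ contains the unit neighborhood of $Z_i\cap\{f_i>\ell\}$. The latter set has measure at most $1/\ell$. By the Gaussian isoperimetric inequality \cite{Bor75},
$$\gamma(f_i>a\ell)\ge R(L)\,\gamma(Z_i\cap\{f_i>\ell\}),\quad\text{for all }\ell\ge L.$$
Here $R(L)\to\infty$ as $L\to\infty$, independently of $V$. Consequently,
$$\int_{Z_i\cap\{f_i>2L\}}f_i\,d\gamma\le2\int_L^\infty\gamma(Z_i\cap\{f_i>\ell\})\,d\ell\le\frac2{aR(L)}.$$

Fix $L$ such that the right side is less than $\delta/8$. By singularity and martingale convergence, $f_i(u)\to\infty$ in probability as $V$ increases and the partition is refined. So we can arrange that $\Prob(u\in Z_i)\le\delta/4$. For $u\notin Z_i$, let $F$ be the first suitable $h$ in an enumeration of $H_0$, and put $F=0$ otherwise. Finally, make the range finite by changing $F$ to $0$ on an event of probability at most $\delta/4$.
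\hfill$\blacksquare$

\subsection{Slow growth of the orbits}
Suppose that many points of a short $\Gamma$-orbit segment are typical for $\sigma_y$. They all pass the test of Lemma \ref{test}, while the information about $y$ has to be supplied only once. We show that this violates \eqref{tail}.

\begin{proposition}\label{growth}
For every $a>0$, we have $\sigma(\{\omega:r(B_m(\omega))\ge m^ar(\omega)\})\to0$, as $m\to\infty$.
\end{proposition}

{\it Proof.} Suppose that this measure is at least $\varepsilon>0$ for infinitely many $m$. We only consider such $m$, and we may assume $a\le1$. Put
$$b=\frac a{16k},\qquad N=\lceil m^b\rceil,\qquad n=\Big\lceil\frac{3\log m}{\log(1/\vartheta)}\Big\rceil,\qquad T=Nmn.$$
Call a subset of $\{1,\dots,2n\}$ {\it small} if it has at most $2n\sqrt\delta$ elements. Fix $\delta>0$ such that $4\delta+3\sqrt\delta\le\varepsilon/4$ and such that, for large $m$, there are at most $m^{b/2}$ small subsets.

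Restrict $\kappa_0$ to a symmetric set of steps of mass at least $1-\delta$, on which the labels lie in a finite set $\mathcal F$ and $\log(r(\gamma\omega)/r(\omega))$ is bounded. Let $(\omega_j)$ be the trimmed chain. By reversibility, the increment of $\log r(\omega_j)$ has mean zero on every invariant set. By Birkhoff's theorem,
\begin{equation}\label{drift}
\tfrac1j\log\big(r(\omega_j)/r(\omega_0)\big)\to0\quad\text{almost surely.}
\end{equation}
Let $F$ be given by Lemma \ref{test} for the pair $(x,y)$ with law $\sigma$ and the time $t_0$. We use the parameter $\delta$ and a constant $Q$ to be chosen later. None of these choices depends on $m$.

\vskip 0.05in
\noindent{\it The starting points.} Take $\omega$ with law $\sigma$. Choose a center $\omega_*\in B_m(\omega)$ with probability proportional to $r$. By \eqref{transport}, the law of $\omega_*$ has density $\varphi(\omega_*)=\sum_{\omega\in B_m(\omega_*)}r(\omega)/r(B_m(\omega))$. The conditional law of $\omega$ given $\omega_*$ is
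$$q(\omega)=\frac{r(\omega)}{\varphi(\omega_*)\,r(B_m(\omega))},\quad\omega\in B_m(\omega_*).$$
Since $\Prob(\varphi(\omega_*)\le m^{-a/2})\le m^{-a/2}$, we have $q(\omega)\le m^{-a/2}$ with probability at least $\varepsilon-o(1)$.

Given $\omega_*$, let $\omega^1,\dots,\omega^N$ be independent with law $q$. Each of them has unconditional law $\sigma$. Write $\omega^i=(o_ix,y)$, with $o_1=e$ and $|o_i|\le2m$. Take an independent noise $w$, and form $x_{t_0}$ and $x_{t_0}^\perp$ from $(x,w)$.

\vskip 0.05in
\noindent{\it The chains.} Choose $m$ independent sequences of proposals. For $i\le N$ and $l\le m$, run the trimmed chain from $\omega^i$ with the $l$-th sequence. All other random choices are independent. Write its $j$-th point as $(g_{ilj}x,y_{ilj})$ and put
$$F_{ilj}=\pi(g_{ilj})^{-1}F(g_{ilj}x_{t_0},y_{ilj}).$$
Call the pair $(i,l)$ {\it regular} if the following hold:
\begin{itemize}
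\item $\omega^i\in G$ and $q(\omega^i)\le m^{-a/2}$;
\item the rejection times up to $2n$ form a small set;
\item every point $\omega'$ visited up to time $2n$ satisfies $r(\omega')\le m^{a/4}r(\omega^i)$.
\end{itemize}
Among the $T$ triples $(i,l,j)$ with $n<j\le2n$, {\it select} those for which $(i,l)$ is regular and $x_{t_0}^\perp(F_{ilj})\ge Q$. Let $U$ be the sum of the selected vectors $F_{ilj}$.

By stationarity, \eqref{drift} and Markov's inequality, each triple is selected with probability at least $\varepsilon-4\delta-3\sqrt\delta-o(1)\ge\varepsilon/2$. Hence
\begin{equation}\label{signal}
\Prob\big(x_{t_0}^\perp(U)\ge Q\varepsilon T/4\big)\ge\varepsilon/4.
\end{equation}

\vskip 0.05in
\noindent{\bf Claim 1.} For large $m$, we have $\E\|U\|^2\le KT$.

\vskip 0.05in
\noindent{\it Proof of Claim 1.} Fix $(i,l,j)$. We sum over $(i',l',j')$ the expectation of $|\langle F_{ilj},F_{i'l'j'}\rangle|$ on the event that $(i',l')$ is regular. By Lemma \ref{correlation}(1), the terms with $(i',l')=(i,l)$ contribute at most $K/2$. By the same lemma, those with $l'\ne l$ contribute at most $T\vartheta^n=o(1)$.

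Let $l'=l$ and $i'\ne i$. Condition on $\omega_*$, on the proposals and on the chain $(i,l)$. Fix the set of rejection times of the chain $(i',l)$ up to time $j'$. This determines $y_{i'lj'}$. Let $\Pi(\omega,\omega')$ be the probability that the chain started at $\omega$ has these rejections and is at $\omega'$ at time $j'$. The kernel $\Pi$ is dominated by a composition of lifts. So $\sum_\omega r(\omega)\Pi(\omega,\omega')\le r(\omega')$. For a regular trajectory from $\omega$ to $\omega'$,
$$q(\omega)\le m^{-a/2}\le m^{-a/4}r(\omega)/r(\omega').$$
Summing over $\omega$ and over the small rejection sets, we obtain for every $h\in\Gamma$
$$\Prob\big((i',l)\text{ is regular and }g_{ilj}g_{i'lj'}^{-1}=h\big)\le m^{b/2-a/4}\le m^{-a/8}.$$
Let $\psi(h)$ be the maximum of $|\langle\xi,\pi(h)\xi'\rangle|$ over $\xi,\xi'$ in the range of $F$. Then $\psi\in\ell^k(\Gamma)$. By H\"older's inequality, each of the remaining terms is at most $\|\psi\|_km^{-a/(8k)}=\|\psi\|_km^{-2b}$. There are at most $Nn$ of them, so they contribute $o(1)$.
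\hfill$\square$

\vskip 0.05in
\noindent{\bf Claim 2.} There is a constant $C_1$, independent of $Q$, such that for large $m$ the vector $U$ belongs to a fixed list of at most $e^{C_1T}$ functions of $x_{t_0}$.

\vskip 0.05in
\noindent{\it Proof of Claim 2.} There are $e^{O(mN)}=e^{o(T)}$ choices for the $o_i$. There are at most $(|\mathcal F|+1)^{2T}$ choices for the labels and rejections, and $2^T$ choices for the selected set. It remains to specify, for the selected triples, the cell which contains $y_{ilj}$ in the partition associated to $F$. The point $y_{ilj}$ depends on $i$ only through the rejection set, which is small. So at most $m\cdot m^{b/2}\cdot n=o(T)$ cells have to be specified.
\hfill$\square$

\vskip 0.05in
By \eqref{signal} and Claim 1, with probability at least $\varepsilon/8$ we have both $\|U\|^2\le8KT/\varepsilon$ and $x_{t_0}^\perp(U)\ge Q\varepsilon T/4$. By Claim 2 and \eqref{tail}, this probability is at most
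$$\exp\Big(C_1T-\frac{Q^2\varepsilon^3}{256K}\,T\Big).$$
If $Q$ was chosen large enough, this tends to $0$ as $m\to\infty$, a contradiction.
\hfill$\blacksquare$

\subsection{Absolute continuity of the square}
Slow growth lets us approximate $\Theta$ by almost invariant measures on pairs of points from the same orbit.

\begin{lemma}\label{pairs}
Take $\omega=(x,y)$ with law $\sigma$. Choose $\omega'=(ox,y)\in B_{2m}(\omega)$ with probability proportional to $r$. Let $\kappa_m$ be the walk on such pairs in which $\omega$ and $\omega'$ take conditionally independent $\kappa_0$-steps with the same proposal. Along a suitable sequence $m\to\infty$, the following hold.
\begin{enumerate}
\item The law of $\omega'$ converges to $\sigma$ in norm, and $o\to\infty$ in probability.
\item $\E[f(x)f'(ox)]\to\int f\otimes f'\,d\Theta$, for all $f,f'\in A$.
\item $\|\kappa_m-\kappa_m^*\|\to0$.
\end{enumerate}
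\end{lemma}

{\it Proof.} By Proposition \ref{growth}, $\frac1J\log(r(B_{4^{2J}}(\omega))/r(\omega))\to0$ in probability. Therefore the average over $J\le j<2J$ of
$$\E\min\Big(1,\log\frac{r(B_{4^{j+1}}(\omega))}{r(B_{4^j}(\omega))}\Big)$$
tends to $0$. So there is a sequence $m\to\infty$ along which
\begin{equation}\label{doubling}
r(B_{4m}(\omega))/r(B_m(\omega))\to1\quad\text{in probability.}
\end{equation}

(1) By \eqref{transport}, the density of $\omega'$ is
$$\sum_{\omega\in B_{2m}(\omega')}\frac{r(\omega)}{r(B_{2m}(\omega))}\ge\frac{r(B_{2m}(\omega'))}{r(B_{4m}(\omega'))}.$$
The right side tends to $1$ in probability, which gives norm convergence. The second assertion holds because $r(B_m(\omega))/r(\omega)\to\infty$.

(2) Let $\mathcal A_mf(\omega)$ be the $r$-average of $f$ over $B_{2m}(\omega)$. It suffices to show that $\mathcal A_mf\to\E[f\mid y]$ in $L^1(\sigma)$, for every bounded $f$. This is clear for functions of $y$.

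For $g\in\Gamma$, let $R_g$ be the Markov kernel which moves $\omega$ to $g^{\pm1}\omega$ with probability $\frac12\min(1,r(g^{\pm1}\omega)/r(\omega))$, and otherwise stays at $\omega$. It is reversible for $r$ and moves points a bounded distance. By \eqref{doubling}, $\mathcal A_m(f-R_gf)\to0$ for bounded $f$. The common fixed vectors of the self-adjoint operators $R_g$ are the $\Gamma$-invariant functions, that is, the functions of $y$. So the functions treated so far span a dense subspace of $L^2(\sigma)$. By (1), $\limsup_m\|\mathcal A_mf\|_1\le\|f\|_1$ for bounded $f$. This proves (2).

(3) Let $p_s$ be the transition kernel of $\kappa_0$ for the proposal $s$. Then $r(\omega)p_s(\omega,\omega_1)=r(\omega_1)p_{\bar s}(\omega_1,\omega)$. By \eqref{transport}, at a step $(\omega,\omega')\to(\omega_1,\omega_1')$ the absolutely continuous part of $\kappa_m^*$ with respect to $\kappa_m$ has density
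$$1_{B_{2m}(\omega_1)}(\omega_1')\,\frac{r(B_{2m}(\omega))}{r(B_{2m}(\omega_1))}.$$
It suffices to show that this density tends to $1$ in $\kappa_m$-probability. By \eqref{doubling}, $\omega'\in B_m(\omega)$ with probability tending to $1$. By (1), both labels are tight. Hence $\omega'_1\in B_{2m}(\omega_1)$ with probability tending to $1$. Since $p_s$ preserves $r$,
$$\frac{r(B_{2m}(\omega_1))}{r(B_{2m}(\omega))}\ge\Prob\big(\omega_1'\in B_{2m}(\omega_1)\mid\omega,s,\omega_1\big).$$
The right side tends to $1$ in probability. As $\kappa_0$ is symmetric, the left side has the same law as its inverse. So it tends to $1$ in probability as well.
\hfill$\blacksquare$

\begin{proposition}\label{square}
We have $\Theta^t\ll\mu\otimes\mu$, for all $t\in(0,\pi/2)$.
\end{proposition}

{\it Proof.} Otherwise $\Theta^t$ is singular, by Lemma \ref{zeroone}. The walks $\kappa_m$ have labels in $\Gamma\times\Gamma\times\Lambda$, and they lie over $\kappa_0$ through the first point. By Lemma \ref{pairs}, there is a finite symmetric set of labels $\mathcal F$, containing the identity, to which $\kappa_m\wedge\kappa_m^*$ gives mass at least $99/100$ for all large $m$. Choose $Q$ with $Q^2>8K\log(2|\mathcal F|)$. Let $F$ be given by Lemma \ref{test} for $c=x_t'$, with $\delta=1/20$.

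Let $w$ be a noise independent of the pair $(\omega,\omega')$. By Lemma \ref{pairs} and mixing, the law of $((x,w),(ox,ow))$ converges on Borel rectangles to the law of $((x,w),(x',w'))$ which defines $\Theta^t$. The event in Lemma \ref{test} is a finite union of such rectangles. So we can fix a large $m$ for which
$$\Prob\big(x_t^\perp(F(x_t,ox_t))\ge Q\big)\ge9/10.$$

Apply Lemma \ref{correlation}(2) to this event and to the trimmed chain with labels in $\mathcal F$. With positive probability, for all large $n$ there is a vector $U=\sum_{j\in I}F_j$ such that $\|U\|^2\le Kn$ and $x_t^\perp(U)\ge Qn/2$. For a fixed initial value of $o$, the vector $U$ belongs to a list of at most $(2|\mathcal F|)^n$ functions of $x_t$. By \eqref{tail}, the probability that this list contains such a vector is at most $(2|\mathcal F|)^ne^{-Q^2n/(8K)}$. This is summable in $n$, and $o$ takes countably many values. The Borel--Cantelli lemma gives a contradiction.
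\hfill$\blacksquare$

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{A}}
Suppose that $D$ is as in Assumption \ref{assumption}, and let $t_0$ be given by Proposition \ref{notac}. Let $\beta$ be the Gaussian kernel at time $t$. By Proposition \ref{square}, the measure $\sigma^t\beta=\Theta^t\otimes\mu$ is absolutely continuous with respect to $\mu\otimes\bar\beta$. So Theorem \ref{cheap} applies for every $t$. We construct a cheap sequence which contradicts it.

Choose a finite symmetric set $\mathcal F\subset\Gamma\times\Lambda$ which contains the identity and carries at least $199/200$ of the mass of $\kappa_0$. Choose $Q$ with $Q^2>8K(k+1)\log(2|\mathcal F|)$. Let $F:X\times Y\to H_0$ be given by Lemma \ref{test} for $\sigma$ and the time $t_0$, with $\delta=1/20$. Let $\mathcal P$ be the associated partition of $Y$.

For $c=(c_1,c_2)\in C=X\times X$, put
$$\hat c=\cos(t_0)c_1+\sin(t_0)c_2,\qquad\hat c^\perp=-\sin(t_0)c_1+\cos(t_0)c_2.$$
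A word of length $n$ in $\mathcal F$, with partial products $(g_j,v_j)$, defines vectors
$$F_j=\pi(g_j)^{-1}F(g_j\hat c,v_jy),\quad1\le j\le n.$$
Let $E_n$ be the set of $(y,c)$ for which there are such a word and a set $I\subset\{1,\dots,n\}$ with
$$|I|\ge n/2,\qquad\hat c^\perp(F_j)\ge Q\ \text{ for }j\in I,\qquad\Big\|\sum_{j\in I}F_j\Big\|^2\le Kn.$$

\vskip 0.05in
\noindent{\bf Claim 1.} The sequence $(E_n)$ is cheap.

\vskip 0.05in
\noindent{\it Proof of Claim 1.} Applying \eqref{tail} for each fixed $y$ gives $(\nu\otimes\bar\beta)(E_n)\le(2|\mathcal F|)^ne^{-Q^2n/(8K)}$. The section $E_n^c$ is determined by the vectors $F(g\hat c,y)$ and by the truth values of the inequalities $(g\hat c^\perp)(F(g\hat c,y))\ge Q$. Here $g$ runs over at most $|\mathcal F|^n$ elements and $y$ runs over representatives of the cells of $\mathcal P$. Since $F$ has finite range, $L(E_n)=O(|\mathcal F|^n)$. The claim follows from the choice of $Q$.
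\hfill$\square$

\vskip 0.05in
\noindent{\bf Claim 2.} For small $t$, we have $(\iota_t\beta)(\liminf_nE_n)>0$.

\vskip 0.05in
\noindent{\it Proof of Claim 2.} Let $Z$ be the space of triples $(y,x,y')$, where $(y,y')$ has law $\iota_t$ and $x$ has conditional law $\sigma_{y'}$. Define a walk $\kappa$ on $Z$ as follows. For the proposal $s$, move $(x,y')$ by a $\kappa_0$-step and move $y$ by $v_s$. This walk lies over $\kappa_0$. Since $\kappa_0$ is symmetric,
$$\|\kappa-\kappa^*\|\le\max_s\|(v_s\times v_s)_*\iota_t-\iota_t\|.$$
By \eqref{almost}, for small $t$ the measure $\kappa\wedge\kappa^*$ gives mass at least $99/100$ to the labels in $\mathcal F$.

Let $w,w'$ be independent noises and put $c=(x_t,w')$. Then $(y,c)$ has law $\iota_t\beta$. As $t\to0$, the points $y$ and $y'$ lie in the same cell of $\mathcal P$ with probability tending to $1$. Given the cell of $y'$, the point $x$ has a bounded density with respect to $\mu$. So its conditional law and that of $x_t$ are close in norm. Consequently, for small $t$,
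$$\Prob\big(\hat c^\perp(F(\hat c,y))\ge Q\big)\ge9/10.$$
The claim now follows from Lemma \ref{correlation}(2), with $W=X\times X$.
\hfill$\square$

\vskip 0.05in
The two claims contradict Theorem \ref{cheap}. Hence every Cartan subalgebra of $M$ is unitarily conjugate to $A$.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{B}}
The kernel of an $\ell^p$-representation is finite, so it is trivial when $\Gamma$ is icc. By Theorem \ref{A} and \cite{Si55}, every free ergodic pmp action with the same II$_1$ factor is orbit equivalent to $\Gamma\car X$. By \cite[Theorem 5.6]{Po05}, the two actions are then conjugate, provided that every cocycle $c:\Gamma\times X\to\Delta$ into a countable group is cohomologous to a homomorphism.

The Gaussian action is mixing and s-malleable, and it has stable spectral gap by Section \ref{gaussian}. Ioana and Tucker-Drob proved that an action of an inner amenable group with these properties is cocycle superrigid \cite[Theorem 11]{TD14}. This settles the first case.

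Suppose now that $\Gamma$ is measure equivalent to $\Gamma_1\times\Gamma_2$, with $\Gamma_1$ non-amenable and $\Gamma_2$ infinite. As in \cite[Section 4]{Dr17}, we transport Popa's spectral gap argument \cite{Po06} through the measure equivalence. Let $\tilde u_g=c_gu_g\in M\bar\otimes L(\Delta)$ be the unitaries associated to $c$. By \cite{Po05} (see also \cite{Fu06}), it suffices to show that $\alpha_t\otimes\mathrm{id}$ converges to the identity uniformly on $\{\tilde u_g\}$.

By \cite{Fu99}, there is a free ergodic pmp action $\Gamma\car Z$ such that an amplification of the inclusion $L^\infty(Z)\subset P=L^\infty(Z)\rtimes\Gamma$ has the form $L^\infty(Z')\subset L^\infty(Z')\rtimes(\Gamma_1\times\Gamma_2)$. Embed $P$ into $N=(L^\infty(Z\times X)\rtimes\Gamma)\bar\otimes L(\Delta)$ by sending $u_g$ to $\tilde u_g$. Define $\tilde N\supset N$ and $\alpha_t$ by adding the noise. Replace the three algebras by their amplifications, and let $(v_h)$ be the canonical unitaries of $\Gamma_1\times\Gamma_2$.

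Consider the representation $\mathrm{Ad}\,v_h$ on $L^2(\tilde N)\ominus L^2(N)=L^2_0(X)\otimes L^2(N)$. Fiberwise over $Z'$, it is the tensor product of $\mathrm{Ad}\,v_h$ on $L^2(N)$ with the composition of $\pi_X$ and the orbit equivalence cocycle. So it is mixing. Its fiberwise $k$-th tensor power embeds in a multiple of the regular representation. Hence it has no almost invariant vectors for $\Gamma_1$.

Put $\delta_t(a)=\alpha_t(a)-E_N(\alpha_t(a))$. If $h$ and $h'$ commute, then
$$\|[v_h,\delta_t(v_{h'})]\|_2\le2\|\alpha_t(v_h)-v_h\|_2.$$
First take $h$ in a suitable finite subset of $\Gamma_1$. The spectral gap and \eqref{transversality}, which also holds for $N$, give uniform convergence on $\Gamma_2$. Next let $h\to\infty$ in $\Gamma_2$. Mixing gives uniform convergence on $\Gamma_1$, and hence on $\Gamma_1\times\Gamma_2$.

Let $b_t$ be the element of minimal $2$-norm in the closed convex hull of $\{v_h\alpha_t(v_h)^*\}$. Then $\|b_t-1\|_2\to0$. Moreover, $b_t$ commutes with $L^\infty(Z')$ and $v_hb_t=b_t\alpha_t(v_h)$ for all $h$. So $ab_t=b_t\alpha_t(a)$ for all $a$ in the amplification of $P$. Thus $\alpha_t$ converges uniformly on its unit ball, and therefore on the unit ball of the factor $P$.
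\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{C}}
Let $\pi_0$ be an $\ell^p$-representation of $\Sigma$. The action coinduced from its Gaussian action is the Gaussian action of $\mathrm{Ind}_\Sigma^\Gamma\pi_0$. The matrix coefficients of vectors supported on single cosets are translates of matrix coefficients of $\pi_0$, extended by zero. So the induced representation is an $\ell^p$-representation. It is faithful because $\Gamma$ is icc. Theorems \ref{A} and \ref{B} now apply.
\hfill$\blacksquare$

\end{document}
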